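\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\title[The quantum Ising model on homogeneous trees]
{Asymptotic completeness\\for the quantum Ising model\\on homogeneous trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\vac}{|\varnothing\rangle}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\begin{abstract}
We study the quantum Ising model in a strong transverse field,
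and its small homogeneous perturbations,
on a homogeneous tree of degree at least $4$.
After a reduction to normal form,
we prove a many--body Strichartz estimate which is linear in the energy.
We deduce that the Haag--Ruelle wave operators are unitary.
Thus the model is asymptotically complete at all energies.
Its scattering operator is nontrivial.
\end{abstract}

\maketitle

\section{Introduction}

Scattering theory predicts that every state of a quantum system
splits eventually into freely moving particles.
For a fixed number of nonrelativistic particles in $\R^d$ this is a theorem,
proved for repulsive potentials by Lavine \cite{La},
for weak potentials by Iorio and O'Carroll \cite{IO},
and for general short range potentials by Sigal and Soffer \cite{SS}.
For a quantum field with an isolated mass shell,
Haag \cite{Ha} and Ruelle \cite{Ru} constructed isometries $\Omega_\pm$
from the Fock space $\cF$ over the one--particle space
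into the physical Hilbert space $\cH$.
The problem of \emph{asymptotic completeness} is to show that
\begin{equation}\label{AC}
\Omega_+\cF=\Omega_-\cF=\cH .
\end{equation}
It is one of the oldest open questions in mathematical quantum field theory.
The known results are of three kinds.
For weakly coupled $P(\phi)_2$ models,
\eqref{AC} holds at two--particle and three--particle energies \cite{SZ,CD}.
Completeness holds at all energies
if the interaction is cut off in space \cite{DG}.
It holds also in models built from a prescribed elastic scattering matrix \cite{Le,DD}.
We refer to \cite{DyG} for a discussion of the general obstacles.

The same problem arises for gapped quantum spin systems,
the standard example being the Ising model in a strong transverse field.
On $\Z^d$, wave operators were constructed by Yarotsky \cite{Ya}
and by Bachmann, Dybalski and Naaijkens \cite{BDN}.
Completeness is known for solvable chains (see e.g.\ \cite{Th})
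and in few--body sectors (see e.g.\ \cite{GS}).
As far as we know, \eqref{AC} has not been proved, on any graph,
for a homogeneous local Hamiltonian
without a conserved particle number or an exact solution.

For classical fields, negative curvature simplifies long time questions.
Anker and Pierfelice \cite{AP} combined kernel estimates with the Kunze--Stein phenomenon
and showed that Klein--Gordon waves on hyperbolic spaces
obey global Strichartz estimates in
\begin{equation}\label{edge}
L^2_t\,L^p_x\qquad\text{with $p>2$ arbitrarily close to $2$.}
\end{equation}
Hence a small nonlinear term is a perturbation for all times,
however close its degree is to $1$.
See \cite{JE} for the Schr\"odinger equation on homogeneous trees
and \cite{DW} for a recent extension to asymptotically hyperbolic manifolds.

In this paper we prove an analogue of \eqref{edge} for a quantum field.
Let $\T$ be the homogeneous tree of degree $q+1\ge4$.
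Put a spin $\frac12$ at each vertex, with Pauli matrices $\sigma^j_x$,
and consider the formal Hamiltonian
\begin{equation}\label{Ising}
\Phi=\sum_{x\in\T}\frac{1-\sigma^3_x}2
+\eps\sum_{\text{edges }\{x,y\}}\sigma^1_x\,\sigma^1_y+\eps\,V .
\end{equation}
Here $\eps\ne0$ is small, and $V$ is any small, exponentially decaying interaction
which is invariant under the automorphisms of $\T$.
The Ising model is the case $V=0$.
Notice that \eqref{Ising} does not conserve the number of flipped spins.
Our main result (Theorem \ref{Main}) states that
\emph{\eqref{AC} holds for \eqref{Ising}}.
The smallness condition depends only on $q$,
and not on the energy or on the number of particles.

The paper is organized as follows.
In Section \ref{Trees} we express a gain similar to the one behind \eqref{edge}
by means of a quadratic form, so that it can be second quantized.
In Section \ref{NormalForm} we change variables in the algebra of observables.
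In the new variables the Hamiltonian $H$ describes hard core bosons,
and each interaction term destroys at least two particles and creates at least two.
This is the quantum analogue of a superlinear term.
Section \ref{Hardy} contains a Hardy inequality for the density of pairs,
which is uniform in the number of particles.
In Section \ref{Strichartz} we deduce the Strichartz estimate
\begin{equation}\label{IntroStrichartz}
\int_\R dt\,\sum_{x,y}|\kappa(x,y)|\,\|\,b_xb_y\,e^{-itH}\psi\,\|^2
\lesssim|\eps|^{-1}\langle\psi,H\psi\rangle ,
\end{equation}
where $b_x$ destroys a particle at $x$
and $\kappa$ is any kernel whose rows and columns have $\ell^1$ norms at most $1$.
In other words, the total number of collisions is bounded by a multiple of the energy.
Asymptotic completeness follows in Section \ref{Completeness}.
In Section \ref{Smatrix} we show,
by a dispersive estimate of Kunze--Stein type,
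that the scattering operator is not the identity.

Let us compare our method with \cite{AP}.
A fixed point argument based on free estimates
would require the coupling to decrease with the number of particles, as in \cite{IO}.
We prove \eqref{IntroStrichartz} directly for the interacting flow,
by a positive commutator in the tradition of Morawetz \cite{Mo} and Lavine \cite{La}.
The exponential growth of $\T$ is essential,
and we make no claim about $\Z^d$.

\section{Analysis on homogeneous trees}
\label{Trees}

Implicit constants depend only on $q$, and $q\ge3$ throughout.
We identify operators on $\ell^2(\T)$ with their kernels
and we use the submultiplicative norm
\[
[\kappa]=\max\Bigl\{\,\sup_x\sum_y|\kappa(x,y)|\,,\ \sup_y\sum_x|\kappa(x,y)|\,\Bigr\},
\]
which dominates the operator norm.

\subsection{Spherical analysis}
The following facts can be found in \cite{FN}.
Let $A_r$ be the kernel equal to $1$ if $d(x,y)=r$ and to $0$ otherwise,
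and let $A=A_1$. Then
\begin{equation}\label{recurrence}
A_2=A^2-(q+1),\qquad A_{r+1}=A\,A_r-q\,A_{r-1}\quad(r\ge2).
\end{equation}
For $r\ge1$ write $A_r=(q+1)\,q^{r-1}\varphi_A(r)$,
where $\varphi_\lambda(r)$ is a polynomial in $\lambda$,
and set $\varphi_\lambda(0)=1$.
The spectrum of $A$ is $[-2\sqrt q,2\sqrt q\,]$, and
\begin{equation}\label{inversion}
F(A)(x,y)=\frac{q+1}{2\pi}\int_{-2\sqrt q}^{2\sqrt q}d\lambda\;
\frac{\sqrt{4q-\lambda^2}}{(q+1)^2-\lambda^2}\;F(\lambda)\,\varphi_\lambda(d(x,y)).
\end{equation}
On this interval,
the expression of $\varphi_\lambda$ by Chebyshev polynomials gives
\begin{equation}\label{spherical}
|\varphi_\lambda(r)|+|\partial_\lambda\varphi_\lambda(r)|\lesssim(1+r)^3\,q^{-r/2},
\qquad\text{hence}\qquad
\|A_r\|\lesssim(1+r)^3\,q^{r/2}.
\end{equation}
The last bound is a radial form of the Kunze--Stein phenomenon.

\subsection{Horocyclic decomposition}
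Fix an end of $\T$.
Every vertex $x$ has a parent $x^-$, in the direction of this end, and $q$ children.
The operator $sf(x)=q^{-1/2}f(x^-)$ is an isometry, and $A=\sqrt q\,(s+s^*)$.
This structure was used for Mourre theory on rooted trees in \cite{AF,GG}.

The \emph{block} $B_j(x)$ of level $j\ge0$ consists of
the $q^j$ vertices which have the same $j$--th ancestor as $x$.
Two blocks are either nested or disjoint.
The projection $E_j=s^js^{*j}$ averages over blocks of level $j$,
and $E_j\to0$ strongly.
Hence the projections $P_j=E_j-E_{j+1}$ are mutually orthogonal and sum to $1$.
Moreover $sP_j=P_{j+1}s$.
As $P_jf$ is constant on blocks of level $j$, we have
\begin{equation}\label{gain}
\|P_jf\|_{p}\le q^{-j(\frac12-\frac1p)}\,\|P_jf\|_2\qquad(2\le p\le\infty).
\end{equation}
Set $\theta=q^{-1/4}$ and
\begin{gather*}
\Theta=\sum\nolimits_j\theta^{j/2}P_j,\qquad
Q=\sum\nolimits_j\theta^jE_j,\qquad
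T=(1-s^2)\,\Theta,\\
m=i\,q^{-1/2}\,(Qs^*-sQ),\qquad
m_0=i\,q^{1/2}\,(s^*-s).
\end{gather*}
Since $[E_j]=1$, the self--adjoint kernels $m$ and $m_0$
satisfy $[m]+[m_0]\lesssim1$.

\begin{lemma}\label{OneBody}
The following properties hold for $f\in\ell^2(\T)$.
\begin{itemize}
\item[(i)] $i[A,m]=T^*T$ and $i[A,m_0]=2q\,P_0$.
\item[(ii)] $\|f\|_\infty^2\lesssim\sum_jq^{-j/2}\|P_jf\|^2\lesssim\|Tf\|^2$.
\item[(iii)] If $k=\sum_nc_nA^n$, then
\[
|\langle f,[k,m]f\rangle|+|\langle f,[k,m_0]f\rangle|
\lesssim\Bigl(\sum\nolimits_n|c_n|\,(6q)^n\Bigr)\,\|Tf\|^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $Q-sQs^*=\Theta^2$ and $\Theta s=\theta^{1/2}s\,\Theta$.
Therefore $[s^*,sQ]=\Theta^2$ and $[s,sQ]=-s\,\Theta^2s=-\Theta s^2\Theta$.
By adding these identities and their adjoints, we get
$i[A,m]=\Theta\,(2-s^2-s^{*2})\,\Theta=T^*T$.
The second formula follows from $[s^*,s]=P_0$.

(ii) The first inequality follows from \eqref{gain} and Cauchy--Schwarz.
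Next,
\[
P_j\Theta f=\sum\nolimits_{0\le l\le j/2}s^{2l}P_{j-2l}\,Tf ,
\]
so that $\theta^j\|P_jf\|^2\le(1+j)\,\|Tf\|^2$.
Multiply by $\theta^j$ and sum over $j$.

(iii) We have $Ts=\theta^{1/2}sT$ and $Ts^*=\theta^{-1/2}(s^*+sP_0)\,T$.
Hence $\|TAf\|\le3q\,\|Tf\|$.
By (i) and the Leibniz rule,
$|\langle f,[A^n,m]f\rangle|\le n\,(3q)^{n-1}\|Tf\|^2$.
The same argument applies to $m_0$, because $P_0=P_0T$.
\end{proof}

\begin{remark}
Integrating (i) along the flow gives $\int dt\,\|Te^{-itA}f\|^2\lesssim\|f\|^2$.
With $\theta$ close to $1$ and \eqref{gain},
one recovers \eqref{edge} on $\T$ for every $p>2$, as in \cite{JE}.
\end{remark}

\section{Normal form}
\label{NormalForm}

Let $b_x$ be the spin flip operator such that $\sigma_x^1=b_x+b_x^*$
and $n_x=b_x^*b_x=\frac12(1-\sigma^3_x)$.
Operators at different sites commute, $b_x^2=0$ and $[b_x,b_x^*]=1-2n_x$.
For a finite set $X$, let $b_X=\prod_{x\in X}b_x$.
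The monomials $b_X^*b_Y$ form a basis of the local observables,
whose norm completion is the quasi--local algebra.

An \emph{interaction} is a formal sum
$\Psi=\sum\Psi_{X,Y}\,b_X^*b_Y$ modulo constants.
It is \emph{self--adjoint} if $\Psi_{Y,X}=\overline{\Psi_{X,Y}}$,
and \emph{homogeneous} if $\Psi_{gX,gY}=\Psi_{X,Y}$ for every automorphism $g$ of $\T$.
Let $\ell(Z)$ be the number of vertices of the smallest subtree containing $Z$, and set
\[
\|\Psi\|_\nu=\sup_x\sum_{X\cup Y\ni x}|\Psi_{X,Y}|\;e^{\nu\,\ell(X\cup Y)} .
\]
If $\Psi$ is self--adjoint and $\|\Psi\|_\nu<\infty$ for some $\nu>0$,
then the closure of the derivation $i[\Psi,\cdot\,]$, defined on local observables,
generates a strongly continuous group of automorphisms $\tau^\Psi_t$
\cite[Theorem 6.2.4]{BR}.
A state $\omega$ is a \emph{ground state}
if $\omega(O^*[\Psi,O])\ge0$ for all $O$ in the domain of this generator.

We write $\Gamma(\kappa)=\sum_{x,y}\kappa(x,y)\,b_x^*b_y$ and $N=\sum_xn_x$,
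and we fix $\mu=5\log q$.
In \eqref{Ising} we assume from now on that $\eps\in\R\smallsetminus\{0\}$,
that $V$ is self--adjoint and homogeneous, and that
\begin{equation}\label{small}
\delta=|\eps|+\|V\|_{\mu+1}\le\delta_0 ,
\end{equation}
where $\delta_0>0$ is small enough, depending only on $q$.

\begin{theorem}\label{Dressing}
There is an automorphism $\alpha$ of the quasi--local algebra,
commuting with the automorphisms of $\T$, such that
$\alpha\circ\tau_t^\Phi=\tau_t^H\circ\alpha$, where
\begin{equation}\label{H}
H=N+\eps\,\Gamma(\tA)+\eps\,W
\end{equation}
has the following properties.
\begin{itemize}
\item[(i)] $\tA=A+k$, where $k=\sum_nc_nA^n$,
$c_n\in\R$ and $\sum_n|c_n|\,(6q)^n\lesssim\delta$.
\item[(ii)] $W$ is self--adjoint, $\|W\|_\mu\lesssim\delta$,
and $W_{X,Y}=0$ unless $|X|\ge2$ and $|Y|\ge2$.
\end{itemize}
Moreover $\beta_x=\alpha^{-1}(b_x)$ lies within $\mathrm O(e^{-(\mu-1)r})$
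of an observable supported in the ball of center $x$ and radius $r$.
\end{theorem}

The proof is given in Appendix A.
Let $\cH$ be the $\ell^2$ space over the finite subsets of $\T$.
Observables act on $\cH$ by
\[
\psi_\eta(x):=(b_x\psi)(\eta)=
\begin{cases}\psi(\eta\cup\{x\})&\text{if }x\notin\eta,\\0&\text{if }x\in\eta.\end{cases}
\]
Let $\omega_0$ be the state defined by the empty configuration $\vac$.
Notice that
\begin{equation}\label{quantization}
\langle\psi,\Gamma(\kappa)\psi\rangle=\sum\nolimits_\eta\langle\psi_\eta,\kappa\,\psi_\eta\rangle .
\end{equation}

\begin{corollary}\label{Ground}
The model \eqref{Ising} has a unique ground state, namely $\omega=\omega_0\circ\alpha$.
Its GNS representation is $\pi(O)=\alpha(O)$ acting on $\cH$,
and its GNS Hamiltonian is the operator \eqref{H}.
This operator is self--adjoint on the domain of $N$,
and $\frac9{10}N\le H\le\frac{11}{10}N$.
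\end{corollary}

\begin{proof}
Set $G=H-N$.
Then $\|G\|_\mu\lesssim|\eps|$,
and $X,Y\ne\varnothing$ in every monomial of $G$.
By Cauchy--Schwarz,
\[
|\langle\psi',G\psi\rangle|\le\sum|G_{X,Y}|\,\|b_X\psi'\|\,\|b_Y\psi\|
\le\|G\|_0\,\|N^{1/2}\psi'\|\,\|N^{1/2}\psi\| .
\]
Apply this to the part of $G$ with $|X|-|Y|=d$.
On $n$--particle vectors, $n\ge1$,
its norm is at most $e^{-\mu|d|}\,(1+|d|)^{1/2}\,n\,\|G\|_\mu$.
Hence $\|G\psi\|\lesssim|\eps|\,\|N\psi\|$.
By the Kato--Rellich theorem, $H$ is self--adjoint on the domain of $N$,
and finitely supported vectors form a core.
Since $H\ge0$, $H\vac=0$ and $HO\vac=[H,O]\vac$ for local $O$,
the state $\omega_0$ is a ground state of $\tau^H$, with GNS Hamiltonian $H$.

Let $\omega'$ be any ground state of $\tau^H$.
Taking $O=b_x$ gives $\omega'(n_x)\le\omega'(b_x^*[G,b_x])$.
If $y\in Y$, then $b_x^*[b_X^*b_Y,b_x]=b_x^*\,C\,b_y$ with $\|C\|\le2$,
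and this term vanishes unless $x\in X\cup Y$.
Thus $\sup_x\omega'(n_x)\le2\,\|G\|_0\sup_x\omega'(n_x)$.
So $\omega'(n_x)=0$ for all $x$, which means that $\omega'=\omega_0$.
\end{proof}

By Theorem \ref{Dressing}.ii,
the subspaces $\{N=0\}$, $\{N=1\}$ and $\{N\ge2\}$ reduce $H$.
The \emph{one--particle space} $\{N=1\}\simeq\ell^2(\T)$
is therefore the spectral subspace of $H$ for the interval $[\frac12,\frac32]$.
In particular it does not depend on the choice of $\alpha$.
The restriction of $H$ to this space is
\[
h=1+\eps\,\tA .
\]

\section{Hardy inequality}
\label{Hardy}

For $\psi$ in the domain of $N$ and for a kernel $\kappa$, set
\[
\cE(\psi)=\sum\nolimits_\eta\|T\psi_\eta\|^2,\qquad
\cP_\kappa(\psi)=\sum\nolimits_{x,y}|\kappa(x,y)|\,\|b_xb_y\psi\|^2 .
\]
For a state with $n$ particles, Lemma \ref{OneBody}.ii gives at once
$\cP_\kappa\lesssim n\,[\kappa]\,\cE$.
We need to remove the factor $n$.

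\begin{theorem}\label{HardyInequality}
We have $\cP_\kappa(\psi)\lesssim[\kappa]\,\cE(\psi)$.
\end{theorem}

In sparsely occupied blocks we use the gain \eqref{gain}.
In crowded blocks we use the fact that hard cores cost kinetic energy.
This principle goes back to Dyson \cite{Dy}.
See \cite{LPS} for its combination with a stopping procedure.

\begin{proof}
Set $K_j=2\,q^{j/4}$ and $e_j=\sum_\eta\|P_j\psi_\eta\|^2$.
By Lemma \ref{OneBody}.ii,
\begin{equation}\label{ej}
\sum\nolimits_jq^{-j/2}\,e_j\lesssim\cE(\psi).
\end{equation}
Call a block $B$ of level $j=j(B)$ \emph{crowded} for a configuration $\xi$
if $|B\cap\xi|\ge2K_j$, and let
\[
\mathcal R=\sum_\xi|\psi(\xi)|^2\sum_{B\text{ crowded for }\xi}q^{-j(B)/2}.
\]

\noindent\textit{Estimate 1}: $\cP_\kappa(\psi)\lesssim[\kappa]\,(\cE(\psi)+\mathcal R)$.
\smallskip

The function $u_\eta(x,y)=(b_xb_y\psi)(\eta)$ is symmetric in $x,y$.
It equals $\psi_{\eta\cup\{y\}}(x)$ if $y\notin\eta$, and $0$ otherwise.
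Let $J=J(x,y,\eta)\ge0$ be the least integer such that
$B_{J+1}(x)$ or $B_{J+1}(y)$ is crowded for $\eta$,
with $J=\infty$ if there is none.
Blocks of level $0$ are never crowded.
So neither $B_j(x)$ nor $B_j(y)$ is crowded for $j\le J$.
At the point $(x,y)$ we have
\begin{equation}\label{telescope}
u_\eta=\sum_{j<J}\bigl\{(P_j\otimes E_j)\,u_\eta+(E_{j+1}\otimes P_j)\,u_\eta\bigr\}
+(E_J\otimes E_J)\,u_\eta ,
\end{equation}
the last term being $0$ if $J=\infty$.
We estimate each term in $\ell^2$, in the variables $(x,y,\eta)$,
with the weight $|\kappa(x,y)|$.

By Jensen's inequality,
\[
|(P_j\otimes E_j)\,u_\eta(x,y)|^2
\le q^{-j}\sum_{y'\in B_j(y)\smallsetminus\eta}|P_j\psi_{\eta\cup\{y'\}}(x)|^2 .
\]
Sum over those $\eta$ for which $j<J$.
Each configuration $\eta\cup\{y'\}$ occurs at most $2K_j+1$ times.
Hence the squared norm of this term is $\lesssim[\kappa]\,q^{-3j/4}\,e_j$.
The term $(E_{j+1}\otimes P_j)\,u_\eta$ obeys the same bound,
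since $B_{j+1}(x)$ is not crowded.
By Cauchy--Schwarz and \eqref{ej},
the sum of these norms over $j$ is $\lesssim([\kappa]\,\cE(\psi))^{1/2}$.

If $J=j$, the square of the last term in \eqref{telescope} is at most
\[
q^{-2j}\sum_{x'\in B_j(x),\;y'\in B_j(y)}|u_\eta(x',y')|^2 .
\]
Sum over those $\eta$ for which $J=j$.
Each configuration $\xi=\eta\cup\{x',y'\}$ occurs at most $(2K_j+2)^2$ times,
and only if $B_{j+1}(x)$ or $B_{j+1}(y)$ is crowded for $\xi$.
Now sum over $x,y$.
Each crowded block of level $j+1$ receives a weight
$\lesssim[\kappa]\,q^{j+1}q^{-2j}K_j^2\lesssim[\kappa]\,q^{-(j+1)/2}$.
Thus the squared norm of the last term is $\lesssim[\kappa]\,\mathcal R$.
\medskip

\noindent\textit{Estimate 2}: $\mathcal R\lesssim\cE(\psi)$.
\smallskip

Let $\gamma\in[1,2]$.
Call $B$ \emph{$\gamma$--minimal} for $\xi$
if $|B\cap\xi|\ge\gamma K_{j(B)}$
and if no smaller block contained in $B$ has this property.
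Every crowded block contains a $\gamma$--minimal block,
and the weights $q^{-j/2}$ decrease geometrically along the blocks containing a given one.
Moreover $q^{-j/2}=\frac14\,q^{-j}K_j^2$ and $K_j\ge2$.
Hence
\[
\sum_{B\text{ crowded}}q^{-j(B)/2}
\lesssim\sum_{B\ \gamma\text{--minimal}}q^{-j(B)}\;|B\cap\xi|\,\bigl(|B\cap\xi|-1\bigr).
\]
The last two factors count the ordered pairs $x\ne y$ in $B\cap\xi$.
Write $\xi=\eta\cup\{x\}$ with $x\notin\eta$, and set
$d_i=d_i(y,\eta)=|B_i(y)\cap\eta|/K_i$.
If $B_j(y)$ is $\gamma$--minimal for $\xi$, then $j\ge1$ and
\begin{equation}\label{window}
\max_{i<j}d_i<\gamma\le d_j+K_j^{-1}.
\end{equation}
Let $\chi_j(y,\eta)$ be the measure of the set of $\gamma\in[1,2]$ satisfying \eqref{window}.
By averaging over $\gamma$, we obtain
\begin{equation}\label{Rbound}
\mathcal R\lesssim\sum_\eta\sum_{y\in\eta}\sum_{j\ge1}
\chi_j(y,\eta)\;q^{-j}\sum_{x\in B_j(y)}|\psi_\eta(x)|^2 .
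\end{equation}
The intervals $(\max_{i<j}d_i,\,d_j]$ are pairwise disjoint. Thus
\begin{equation}\label{chi}
\sum\nolimits_j\chi_j\le1+\sum\nolimits_jK_j^{-1}\lesssim1,
\qquad\text{and}\qquad
\chi_j\ne0\ \Longrightarrow\ d_i<2\quad\forall\,i<j .
\end{equation}
Fix $\eta$ and let $f=\psi_\eta$.
For $y\in\eta$, the hard core condition reads $f(y)=0$.
Hence $E_jf(y)=-\sum_{i<j}P_if(y)$, and
\begin{equation}\label{variance}
q^{-j}\sum_{B_j(y)}|f|^2
=q^{-j}\sum_{B_j(y)}|(1-E_j)f|^2+\Bigl|\sum_{i<j}P_if(y)\Bigr|^2 .
\end{equation}
By \eqref{chi}, a block of level $j$ contains
at most $2qK_{j-1}$ points $y\in\eta$ with $\chi_j\ne0$.
So the first term in \eqref{variance},
multiplied by $\chi_j$ and summed over $y$ and $j$, is
\[
\lesssim\sum\nolimits_jq^{-3j/4}\,\|(1-E_j)f\|^2
\lesssim\sum\nolimits_iq^{-3i/4}\,\|P_if\|^2 .
\]
For the second term we use Cauchy--Schwarz, \eqref{chi},
and the fact that $P_if$ is constant on blocks of level $i$.
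Its contribution is
\[
\lesssim\sum_iq^{i/4}\sum_{y\in\eta,\;d_i<2}|P_if(y)|^2
\le\sum_iq^{i/4}\;2K_i\,q^{-i}\,\|P_if\|^2
\lesssim\sum_iq^{-i/2}\,\|P_if\|^2 .
\]
Summing over $\eta$ and using \eqref{ej} and \eqref{Rbound}, we get Estimate 2.
\end{proof}

\section{Strichartz estimates}
\label{Strichartz}

We associate with $W$ the symmetric kernel
\[
w(x,y)=\sum_X\sum_{Y\supset\{x,y\}}|Y|\,|W_{X,Y}| .
\]
By Theorem \ref{Dressing}.ii, $[w]\lesssim\delta$.
Since $|Y|\ge2$ in every monomial of $W$, Theorem \ref{HardyInequality} gives
\begin{equation}\label{Wbound}
\sum\nolimits_{X,Y}|W_{X,Y}|\,\|b_Y\psi\|^2\le\cP_w(\psi)\lesssim\delta\,\cE(\psi).
\end{equation}

\subsection{The interacting flow}

\begin{theorem}\label{ManyBody}
For every $\psi$ in the domain of $H$,
\[
\int_\R dt\;\cE(e^{-itH}\psi)\lesssim|\eps|^{-1}\,\langle\psi,H\psi\rangle .
\]
In particular \eqref{IntroStrichartz} holds.
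\end{theorem}

\begin{proof}
Let $m_1=m+L\,m_0$ and $M=\Gamma(m_1)$,
where $L=L(q)>0$ is chosen in Step 2.
Write $\langle O\rangle=\langle\psi,O\psi\rangle$.
We claim that
\begin{equation}\label{Morawetz}
\bigl\langle\,i\,[\,\Gamma(\tA)+W,M\,]\,\bigr\rangle\ge\tfrac14\,\cE(\psi).
\end{equation}
Both sides are continuous quadratic forms on the domain of $N$.
So we may assume that $\psi$ is finitely supported,
and then all sums below converge absolutely.

For any two kernels, the relation $[b_y,b_y^*]=1-2n_y$ yields
\begin{equation}\label{commutator}
\begin{aligned}
{}[\Gamma(\kappa),\Gamma(\kappa')]&=\Gamma([\kappa,\kappa'])\\
&-2\sum_{x,y,z}\bigl\{\kappa(x,y)\,\kappa'(y,z)-\kappa'(x,y)\,\kappa(y,z)\bigr\}\,b_x^*\,n_y\,b_z .
\end{aligned}
\end{equation}
Since $\langle b_x^*n_yb_z\rangle=\langle b_xb_y\psi,b_yb_z\psi\rangle$,
Cauchy--Schwarz gives
\begin{equation}\label{error}
\bigl|\bigl\langle[\Gamma(\kappa),\Gamma(\kappa')]-\Gamma([\kappa,\kappa'])\bigr\rangle\bigr|
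\le4\,\bigl([\kappa]\,[\kappa']\,\cP_\kappa(\psi)\,\cP_{\kappa'}(\psi)\bigr)^{1/2}.
\end{equation}

\noindent\textit{Step 1}: \textit{adjacent pairs.}
Set $C_x=\sum_{y^-=x}b_y$ and $N_x=\sum_{y^-=x}n_y$.
These operators commute with $n_x$.
We have $0\le C_x^*C_x\le qN_x$ and
$q\,\Gamma(P_0)=\sum_x(qN_x-C_x^*C_x)$.
By \eqref{commutator},
\begin{align*}
q\,[\Gamma(s^*),\Gamma(s)]
&=q\,\Gamma(P_0)-2\sum\nolimits_xn_xN_x+2\sum\nolimits_xn_x\,C_x^*C_x\\
&=\sum\nolimits_x\Bigl\{(1-n_x)\,(qN_x-C_x^*C_x)+n_x\bigl((q-2)N_x+C_x^*C_x\bigr)\Bigr\}.
\end{align*}
As $\cP_A(\psi)=2\sum_x\langle n_xN_x\rangle$, it follows that
\begin{equation}\label{step1}
\bigl\langle i[\Gamma(A),\Gamma(m_0)]\bigr\rangle
=2q\,\bigl\langle[\Gamma(s^*),\Gamma(s)]\bigr\rangle\ge(q-2)\,\cP_A(\psi).
\end{equation}

\noindent\textit{Step 2}: \textit{the main term.}
By Lemma \ref{OneBody}.i and \eqref{quantization},
$\langle\Gamma(i[A,m])\rangle=\cE(\psi)$.
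By Theorem \ref{HardyInequality}, $\cP_m\lesssim\cE$.
Hence \eqref{error} gives
\[
\bigl\langle i[\Gamma(A),\Gamma(m)]\bigr\rangle
\ge\cE(\psi)-\mathrm O\bigl(\cP_A(\psi)^{1/2}\,\cE(\psi)^{1/2}\bigr)
\ge\tfrac12\,\cE(\psi)-L\,\cP_A(\psi),
\]
for a suitable $L=L(q)$.
Since $q\ge3$, we deduce from \eqref{step1} that
$\langle i[\Gamma(A),M]\rangle\ge\frac12\,\cE(\psi)$.
\smallskip

\noindent\textit{Step 3}: \textit{the remainders.}
Theorem \ref{Dressing}.i implies $[k]\lesssim\delta$.
So Lemma \ref{OneBody}.iii, \eqref{error} and Theorem \ref{HardyInequality} give
$|\langle[\Gamma(k),M]\rangle|\lesssim\delta\,\cE(\psi)$.

As for $W$, we have
\[
[b_Y,M]=\sum_{y\in Y}\sum_zm_1(y,z)\,(1-2n_y)\,b_{Y\smallsetminus\{y\}}\,b_z .
\]
If $|Y|\ge2$, the product $b_{Y\smallsetminus\{y\}}$ contains a factor $b_{y'}$. Thus
\[
\|[b_Y,M]\psi\|^2\le|Y|\,[m_1]\sum_{y,y'\in Y}\sum_z|m_1(y,z)|\,\|b_{y'}b_z\psi\|^2 .
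\]
The kernel $\kappa(y',z)=\sum_yw(y',y)\,|m_1(y,z)|$ satisfies $[\kappa]\lesssim\delta$.
Therefore
\begin{equation}\label{Wbound2}
\sum\nolimits_{X,Y}|W_{X,Y}|\,\|[b_Y,M]\psi\|^2\lesssim\cP_\kappa(\psi)\lesssim\delta\,\cE(\psi).
\end{equation}
Finally
$\langle[b_X^*b_Y,M]\rangle
=\langle b_X\psi,[b_Y,M]\psi\rangle-\langle[b_X,M]\psi,b_Y\psi\rangle$
and $|W_{X,Y}|=|W_{Y,X}|$.
By \eqref{Wbound}, \eqref{Wbound2} and Cauchy--Schwarz,
$|\langle[W,M]\rangle|\lesssim\delta\,\cE(\psi)$.
This proves \eqref{Morawetz} if $\delta_0$ is small.
\smallskip

\noindent\textit{Step 4}: \textit{integration.}
Let $\psi(t)=e^{-itH}\psi$.
As $M$ commutes with $N$, \eqref{Morawetz} says that
\[
\eps^{-1}\,\tfrac d{dt}\,\langle\psi(t),M\psi(t)\rangle\ge\tfrac14\,\cE(\psi(t)).
\]
On the other hand, by \eqref{quantization} and Corollary \ref{Ground},
\[
|\langle\psi(t),M\psi(t)\rangle|\lesssim\langle\psi(t),N\psi(t)\rangle\lesssim\langle\psi,H\psi\rangle .
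\]
It remains to integrate in $t$.
\end{proof}

\begin{remark}
The assumption $q\ge3$ is needed in \eqref{step1}.
Our argument does not cover the tree of degree $3$.
\end{remark}

\subsection{The free flow}
Let $\cF=\bigoplus_n\cF_n$ be the bosonic Fock space over $\ell^2(\T)$,
where $\cF_n$ consists of the symmetric functions in $\ell^2(\T^n)$.
Let $a_x$ be the annihilation operators
and let $H_0=\sum h(x,y)\,a_x^*a_y$ be the second quantization of $h$.
For $\phi\in\cF_n$ with $n\ge1$, set
\[
\cE_0(\phi)=\sum_{x_2,\dots,x_n}\ \sup_{x_1}\,|\phi(x_1,\dots,x_n)|^2 .
\]
Then
\begin{equation}\label{freepairs}
\sum\nolimits_{x,y}|\kappa(x,y)|\,\|a_xa_y\phi\|^2\le n^2\,[\kappa]\,\cE_0(\phi).
\end{equation}

\begin{lemma}\label{Free}
We have $\int_\R dt\;\cE_0(e^{-itH_0}\phi)\lesssim|\eps|^{-1}\,\|\phi\|^2$.
\end{lemma}

\begin{proof}
By Lemma \ref{OneBody}, $i[\tA,m]\ge\frac12\,T^*T$.
Let $m$ and $T$ act on the variable $x_1$,
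integrate the derivative of the expectation of $m$,
and apply Lemma \ref{OneBody}.ii.
\end{proof}

\section{Asymptotic completeness}
\label{Completeness}

For $f\in\ell^1(\T)$, let $a^*(f)=\sum_xf(x)\,a_x^*$
and consider the Haag--Ruelle creation operator
\[
\beta_t^*(f)=\sum\nolimits_x(e^{-ith}f)(x)\;\tau_t^\Phi(\beta_x^*).
\]
The series converges in norm, since $[h]<\infty$.
By Theorem \ref{Dressing}, $\beta_x^*$ is exponentially localized
and creates a one--particle state from the ground state.

\begin{theorem}\label{Main}
Let $q\ge3$ and consider the model \eqref{Ising} under the assumption \eqref{small}.
Then the limits
\begin{equation}\label{HR}
\Omega_\pm\;a^*(f_1)\cdots a^*(f_n)\vac
=\lim_{t\to\pm\infty}\pi\bigl(\beta_t^*(f_1)\cdots\beta_t^*(f_n)\bigr)\vac
\end{equation}
exist for all $n$ and all $f_1,\dots,f_n\in\ell^1(\T)$.
They define unitary operators $\Omega_\pm$ from $\cF$ onto $\cH$,
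and $H\,\Omega_\pm=\Omega_\pm H_0$.
\end{theorem}

\begin{proof}
We follow Kato's method of smooth perturbations \cite{Ka}.
Identify $\cH$ with the subspace of $\cF$ where no site is occupied twice,
and let $I$ be the orthogonal projection onto $\cH$.
Since $Ia_x^*=b_x^*I$, the vector on the right of \eqref{HR} equals
\[
e^{itH}I\,e^{-itH_0}\,a^*(f_1)\cdots a^*(f_n)\vac .
\]
So it suffices to show that $e^{itH}Ie^{-itH_0}$
converges strongly to a unitary operator.
The intertwining relation is then automatic.

On $\cH$ we have $a_x=b_x$ and $a_x^*=b_x^*+a_x^{*2}\,b_x$. Hence
\[
(H-H_0)\,\psi=\eps\,W\psi-\eps\sum\nolimits_{x,y}\tA(x,y)\,a_x^{*2}\,b_xb_y\psi
\]
for $\psi$ in the domain of $H$.
Let $\phi\in\cF_n$ with $n\ge1$, the case $n=0$ being trivial.
If $x\ne y$ belong to $X$, then $\|b_XI\phi\|\le\|a_xa_y\phi\|$,
as one sees in the occupation number basis.
By Cauchy--Schwarz, \eqref{Wbound},
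Theorem \ref{HardyInequality} and \eqref{freepairs},
\[
|\langle(H-H_0)\psi,\phi\rangle|\lesssim n\,|\eps|\;\cE(\psi)^{1/2}\,\cE_0(\phi)^{1/2}.
\]
Consequently, the increment of $\langle e^{-itH}\psi,e^{-itH_0}\phi\rangle$
over an interval $[t_1,t_2]$ is
\begin{equation}\label{Cauchy}
\lesssim n\,\Bigl\{|\eps|\int_{t_1}^{t_2}\!dt\;\cE(e^{-itH}\psi)\Bigr\}^{\frac12}
\Bigl\{|\eps|\int_{t_1}^{t_2}\!dt\;\cE_0(e^{-itH_0}\phi)\Bigr\}^{\frac12}.
\end{equation}
Both factors are controlled by Theorem \ref{ManyBody} and Lemma \ref{Free}.

First fix $\psi$ and take the supremum in \eqref{Cauchy} over unit vectors $\phi\in\cF_n$.
This shows that the component of $e^{itH_0}e^{-itH}\psi$ in $\cF_n$
converges as $t\to\pm\infty$.
The components with more than $n$ particles
have total squared norm $\lesssim n^{-1}\langle\psi,H\psi\rangle$, uniformly in $t$.
Hence $e^{itH_0}e^{-itH}\psi$ converges.
By density, we obtain isometries $\widetilde\Omega_\pm:\cH\to\cF$.

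Next fix $\phi\in\cF_n$ and take the supremum
over unit vectors $\psi$ in the spectral subspace $\{H\le\Lambda\}$.
This shows that the projection of $e^{itH}Ie^{-itH_0}\phi$ on that subspace converges.
The remaining part has squared norm $\lesssim n\,\Lambda^{-1}\|\phi\|^2$, uniformly in $t$.
Hence the strong limits $\Omega_\pm$ exist, and $\Omega_\pm^*=\widetilde\Omega_\pm$.

Finally,
$\|(1-I)\,e^{-itH_0}\phi\|^2\le\sum_x\|a_x^2\,e^{-itH_0}\phi\|^2$
is integrable in $t$, by \eqref{freepairs} and Lemma \ref{Free}.
It tends to $0$ along suitable sequences $t\to\pm\infty$,
so that $\|\Omega_\pm\phi\|=\|\phi\|$.
As $\Omega_\pm$ is a contraction, this gives $\Omega_\pm^*\Omega_\pm\phi=\phi$.
Thus $\Omega_\pm$ and $\Omega_\pm^*$ are both isometries.
\end{proof}

\begin{corollary}
Let $[h_-,h_+]$ be the spectrum of $h$.
Then the spectrum of $H$ is $\{0\}\cup\bigcup_{n\ge1}[nh_-,nh_+]$,
and it is purely absolutely continuous on the orthogonal complement of the ground state.
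\end{corollary}

\begin{proof}
By \eqref{inversion}, $A$ has purely absolutely continuous spectrum.
So does $h$, because $\lambda+\sum c_n\lambda^n$
has derivative at least $\frac12$ on the spectrum of $A$.
The statement follows for $H_0$, hence for $H$.
\end{proof}

\begin{remark}
The intervals $[nh_-,nh_+]$ overlap as soon as $n\gtrsim|\eps|^{-1}$.
At such energies, energy conservation no longer fixes the number of outgoing particles.
Theorem \ref{Main} covers this range too,
in contrast with the few--particle results \cite{SZ,CD,GS}.
\end{remark}

\section{The scattering operator}
\label{Smatrix}

Let $\cS=\Omega_+^*\Omega_-$.
On $\cF_2$, set $\tA_2=\tA\otimes1+1\otimes\tA$,
\,$U_t=e^{-it\tA_2}$, \,$DF(x)=F(x,x)$ and
$\|F\|_*^2=\sum_x\bigl(\sum_y|F(x,y)|\bigr)^2$.
The following dispersive estimate is proved by the method of \cite[Section 4]{AP}.

\begin{lemma}\label{Dispersive}
We have $\|DU_tF\|\lesssim(1+|t|)^{-2}\,\|F\|_*$.
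\end{lemma}

\begin{proof}
Let $v_t$ be the kernel of $e^{-it\tA}$.
One integration by parts in \eqref{inversion}, together with \eqref{spherical}, gives
\[
|v_t(x,y)|\lesssim(1+|t|)^{-1}\,(1+r)^3\,q^{-r/2},\qquad r=d(x,y).
\]
By \eqref{spherical} again, the radial kernel $|v_t(x,y)|^2$ has operator norm
\[
\lesssim(1+|t|)^{-2}\sum\nolimits_r(1+r)^9\,q^{-r/2}\lesssim(1+|t|)^{-2}.
\]
Finally $2\,|v_t(z,x)\,v_t(z,y)|\le|v_t(z,x)|^2+|v_t(z,y)|^2$ and $F$ is symmetric.
Hence $|DU_tF(z)|\le\sum_x|v_t(z,x)|^2\sum_y|F(x,y)|$.
\end{proof}

\begin{theorem}
Under the assumptions of Theorem \ref{Main}, $\|\cS-1\|\gtrsim1$.
\end{theorem}

\begin{proof}
Assume that $\eps>0$. Otherwise exchange $\Omega_+$ and $\Omega_-$.
Let $\phi\in\cF_2$ be the characteristic function of a point $(o,o)$,
let $\psi(t)=e^{-it(H-2)/\eps}\,\Omega_-\phi$,
and let $u(t)$ be the component of $\psi(t)$ in $\cF_2$.
By Theorem \ref{ManyBody}, $\int dt\,\cE(\psi(t))\lesssim1$.
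We have
\[
Du=0,\qquad i\,\partial_tu=\tA_2u+D^*g+R ,
\]
where $g=-D\tA_2u$ and $R$ is the component of $W\psi$ in $\cF_2$.
Explicitly, $R$ vanishes on the diagonal and
$R(x,y)=2^{-1/2}\sum_YW_{\{x,y\},Y}\,\psi(Y)$ elsewhere.
As $|\psi(Y)|\le\|b_Y\psi\|$,
Theorem \ref{HardyInequality} and \eqref{Wbound} yield
\[
\int dt\,\|g\|^2\lesssim1,\qquad\int dt\,\|R\|_*^2\lesssim\delta^2 .
\]
Consider the operators
\[
\cT F(t)=DU_tF,\qquad
\cK g(t)=\int_{-\infty}^tdt'\;DU_{t-t'}D^*g(t').
\]
By Lemmas \ref{Free} and \ref{Dispersive},
$\cT$ is bounded from $\cF_2$ to $L^2(\R;\ell^2(\T))$
and $\cK$ is bounded on the latter space, with norms $\lesssim1$.
The operators $DU_tD^*$ have the radial kernels $v_t(x,y)^2$,
so they are functions of $A$.
Hence $\cK$ and $\cT\cT^*$, which are convolutions in time, commute.

Now $U_{-t}\,u(t)$ tends to $\phi$ as $t\to-\infty$,
and to the component $(\cS\phi)_2$ of $\cS\phi$ in $\cF_2$ as $t\to+\infty$.
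Apply Duhamel's formula, and estimate the contribution of $R$
by the dual of Lemma \ref{Free} and by Lemma \ref{Dispersive} respectively.
We get
\[
(\cS\phi)_2-\phi=-i\,\cT^*g+\mathrm O(\delta),\qquad
0=Du=\cT\phi-i\,\cK g+\mathrm O(\delta).
\]
Therefore $\cT\cT^*\cT\phi=i\,\cK\,\cT\cT^*g+\mathrm O(\delta)$
and, by Jensen's inequality,
\[
\|\cT\phi\|^3\le\|\cT\cT^*\cT\phi\|\lesssim\|\cS\phi-\phi\|+\delta .
\]
But $\|DU_t\phi\|\ge1-2\,\|\tA\|\,|t|$, so that $\|\cT\phi\|\gtrsim1$.
The result follows if $\delta_0$ is small.
\end{proof}

\section*{Appendix A}

In this appendix we prove Theorem \ref{Dressing}.
Removing the terms which act on the vacuum or on a single particle
is the clothing procedure of Greenberg and Schweber \cite{GrS}.
Related convergent expansions for spin systems can be found in \cite{Ya,FP}.
We use a Newton iteration.

Call a nonconstant monomial $b_X^*b_Y$ \emph{good}
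if $|X|=|Y|=1$ or if $|X|,|Y|\ge2$, and \emph{bad} otherwise.
Let $\Pi$ be the projection onto bad monomials.
Let $\|\cdot\|_\nu^+$ be the norm $\|\cdot\|_\nu$ with the extra weight $|X|+|Y|$.
For an observable $O=\sum O_{X,Y}\,b_X^*b_Y$ and a fixed vertex $o$, set
$|O|_\nu=\sum|O_{X,Y}|\,e^{\nu\,\ell(X\cup Y\cup\{o\})}$.
This norm dominates the operator norm.
\medskip

\noindent\textbf{Lemma A.1.}
\textit{Let $\gamma>0$ and $\nu-\gamma\ge1$.
\begin{itemize}
\item[(i)] For all interactions $S,\Psi$ and all $j\ge1$,
\[
\tfrac1{j!}\,\|(\ad S)^j\Psi\|_{\nu-\gamma}\le\bigl(2e\,\|S\|_\nu/\gamma\bigr)^j\,\|\Psi\|_\nu .
\]
The same holds for an observable in place of $\Psi$, with the norms $|\cdot|$.
\item[(ii)] If $\Pi G=0$, then $\|\Pi[S,G]\|_\nu\le10\,\|G\|_\nu\,\|S\|_\nu^+$.
\end{itemize}}

\begin{proof}
Two monomials commute unless their supports $Z,Z'$ meet.
In that case their product is a signed sum of at most $2^{|Z\cap Z'|}$ monomials
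supported in $Z\cup Z'$, and
$\ell(Z\cup Z')\le\ell(Z)+\ell(Z')-|Z\cap Z'|$.
So for $\nu'\ge1$ the monomials of the commutator have total weight
at most $2\,e^{\nu'\ell(Z)}e^{\nu'\ell(Z')}$.

(i) The distinguished vertex in the norm lies in one of the two supports, say $Z$.
The sum over the monomials meeting $Z$ costs a factor
$|Z|\le(e\gamma)^{-1}e^{\gamma\ell(Z)}$.
Thus $\|[S,\Psi]\|_{\nu-\gamma}\le\frac2\gamma\,\|S\|_\nu\|\Psi\|_\nu$,
and likewise for observables.
Apply this $j$ times with $\gamma/j$ and use $j^j\le e^jj!$.

(ii) Consider a monomial $b_X^*b_Y$ of $G$, with support $Z$.
Mark two points of $X$ and two points of $Y$,
or all points of $Z$ if $|X|=|Y|=1$.
Multiplication by a monomial of $S$, with support $Z'$,
does not change the factors outside $Z'$.
So the commutator has no bad part unless $Z'$ contains a marked point.
If the distinguished vertex lies in $Z$,
the sum over $Z'$ therefore costs a factor $4$.
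If it lies in $Z'$, the sum over $Z$ costs a factor $|Z'|$,
which is absorbed by $\|S\|_\nu^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Dressing}]
Set $\nu_n=\mu+2^{-n}$ and $\gamma_n=2^{-n-1}$.
We construct self--adjoint homogeneous interactions
$\Phi_n=N+G_n+R_n$, with $G_n$ good and $R_n$ bad, starting from $\Phi_0=\Phi$.
Let $g_n=\|G_n\|_{\nu_n}$ and $r_n=\|R_n\|_{\nu_n}$. Initially
\[
G_0=\eps\,\Gamma(A)+\eps\,(1-\Pi)V,\qquad g_0+r_0\lesssim|\eps| .
\]

Assume that $g_n\le\frac1{60}$ and $r_n\le\frac{\gamma_n}{100}$.
The operator $\ad N$ multiplies $b_X^*b_Y$ by $|X|-|Y|$.
For a bad monomial, this number is at least $\frac13(|X|+|Y|)$ in absolute value.
By Lemma A.1.ii and a Neumann series, the equation
\[
\Pi\,[S_n,N+G_n]=-R_n
\]
has a unique bad solution with $\|S_n\|^+_{\nu_n}<\infty$,
and $\|S_n\|^+_{\nu_n}\le6\,r_n$.
By uniqueness, $iS_n$ is self--adjoint and homogeneous.
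Put $\Phi_{n+1}=e^{\ad S_n}\Phi_n$, that is,
\[
\Phi_{n+1}=N+G_n+(1-\Pi)[S_n,G_n]+[S_n,R_n]+\sum_{j\ge2}\tfrac1{j!}\,(\ad S_n)^j\,\Phi_n .
\]
Since $\|[S_n,N]\|_{\nu_n}\le6\,r_n$, Lemma A.1.i gives
\[
r_{n+1}\lesssim4^n\,r_n^2,\qquad
\|G_{n+1}-G_n\|_{\nu_{n+1}}\lesssim2^n\,g_n\,r_n+4^n\,r_n^2 .
\]
For small $\eps$ we obtain by induction $r_n\le8^{-n}r_0$ and $g_n\lesssim|\eps|$.
So the construction never stops,
and $\Phi_n$ converges in $\|\cdot\|_\mu$ to $H=N+G$,
where $G$ is good and $\|G-G_0\|_\mu\lesssim\eps^2$.

Write $G=\eps\,(\Gamma(A+k)+W)$,
where $W$ collects the monomials with $|X|,|Y|\ge2$.
Then (ii) holds.
The kernel $k$ is invariant and self--adjoint.
Hence $k=\sum_rk_rA_r$, with $k_r\in\R$ and $|k_r|\lesssim\delta\,q^{-5r}$.
By \eqref{recurrence}, $A_r$ is a polynomial of degree $r$ in $A$,
whose coefficients have absolute sum at most $(q+2)^r$.
As $6q\,(q+2)<q^5$, we get (i).

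It remains to construct $\alpha$.
Let $\alpha_n$ be the time one map of the dynamics generated by the interaction $-iS_n$.
By Lemma A.1.i, it is given by the series $e^{\ad S_n}$, and
\begin{equation}\label{alphan}
|\alpha_n^{\pm1}(O)-O|_{\nu-\gamma_n}\lesssim4^{-n}\,|\eps|\,|O|_\nu
\qquad(2\le\nu\le\nu_n).
\end{equation}
Let $\alpha^{(n)}=\alpha_{n-1}\circ\dots\circ\alpha_0$ and let $O$ be local.
By \eqref{alphan}, $\alpha^{(n)}(O)$ converges in the norm $|\cdot|_\mu$.
The sequence $(\alpha^{(n)})^{-1}(O)$ converges in operator norm,
because its increments have the norms $\|\alpha_n^{-1}(O)-O\|$.
Hence $\alpha^{(n)}$ converges strongly to an automorphism $\alpha$,
which commutes with the automorphisms of $\T$.
By \eqref{alphan} again, $|(\alpha^{(n)})^{-1}(b_o)|_{\mu-1}$ is bounded.
This gives the localization of $\beta_x$.

Finally, the Jacobi identity and the absolute convergence of our series imply
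\[
\alpha^{(n)}([\Phi,O])=[\Phi_n,\alpha^{(n)}(O)] .
\]
In the limit, $\alpha([\Phi,O])=[H,\alpha(O)]$.
Here $\alpha(O)$ lies in the domain of the generator of $\tau^H$,
since $|\alpha(O)|_\mu<\infty$.
Local observables form a core for the generator of $\tau^\Phi$.
Therefore $\alpha\circ\tau_t^\Phi=\tau_t^H\circ\alpha$.
\end{proof}

\end{document}
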